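\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SYT}{\mathsf{SYT}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\sqrt{-1}}

\begin{document}

\title[Promotion on staircase tableaux and cyclic sieving phenomenon]
{Promotion on staircase tableaux and cyclic sieving phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that promotion on standard Young tableaux of staircase shape, ordinary or shifted, exhibits the cyclic sieving phenomenon with the product polynomials conjectured by Hopkins. These polynomials are normalized limits of $q$-dimensions of types $C$ and $D$. We identify their values at roots of unity with degrees of Wronski maps restricted to fixed subspaces. As applications, we obtain the conjectured cyclic sieving phenomenon for rotation of the reduced words of the longest permutation, and explicit formulas for the number of orbits of every size.
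\end{abstract}

\maketitle

\section*{Introduction}

Suppose that a finite cyclic group $C$ acts on a finite set $X$, and let $f(q)\in\Z_{\ge0}[q]$. Following Reiner, Stanton and White \cite{RSW04}, one says that $(X,C,f(q))$ exhibits the \emph{cyclic sieving phenomenon} when every element of $C$ of order $d$ has exactly $f(\zeta_d)$ fixed points, where $\zeta_d=e^{2\pi\ii/d}$.

A basic source of cyclic actions is Sch\"utzenberger's \emph{promotion} $\pr$ on the set $\SYT(\la)$ of standard tableaux of an ordinary or shifted shape $\la$. Haiman \cite{Hai92} showed that $\pr^{|\la|}$ is the identity or transposition for four families of shapes: rectangles, staircases, shifted trapezoids and shifted double staircases. For rectangles, cyclic sieving is a theorem of Rhoades \cite{Rho10}. Shifted trapezoids reduce to rectangles by an equivariant bijection of Haiman. In the same spirit, Petersen and Serrano \cite{PS10} obtained cyclic sieving for the reduced words of the longest element in type $B$.

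The staircase $\delta_n=(n,n-1,\ldots,1)$, which governs the reduced words in type $A$, is not covered by these results. Put $N=n(n+1)/2$, and let $\sigma_n$ be the \emph{shifted} shape with rows $n,n-1,\ldots,1$. Hopkins \cite{Hop} conjectured that
\begin{equation*}
e_{\delta_n}(q)=\frac{\prod_{j=1}^N(1-q^{2j})}{\prod_{1\le i\le j\le n}(1-q^{i+j})},
\qquad
e_{\sigma_n}(q)=\frac{\prod_{j=1}^N(1-q^{j})}{\prod_{0\le i<j\le n}(1-q^{i+j})}
\end{equation*}
are sieving polynomials for promotion on $\SYT(\delta_n)$ and $\SYT(\sigma_n)$, for cyclic groups of orders $2N$ and $N$. To our knowledge, the reduced word form of the first statement goes back to Williams \cite{Wil13}.

The closest earlier work is the following. Pon and Wang \cite{PW11} embedded staircase tableaux equivariantly into rectangular ones and raised the problem of finding a sieving polynomial. Purbhoo reproved Rhoades' theorem with the Wronski map \cite{Pur13}, and developed the corresponding geometry for the orthogonal Grassmannian \cite{Pur10b,Pur11} and the Lagrangian Grassmannian \cite{Pur18}. In the last paper he described the fixed points of promotion on staircases in terms of ribbon tableaux. We know of no published proof of either sieving statement. The recent paper \cite{HKP26} concerns a different action, on plane partitions of staircase shape.

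In this paper, we prove both statements for every $n$ (Theorem~\ref{Thm: main}). We also show, for $n\ge2$, that an element of order $d$ has a fixed point exactly when $d$ is an odd divisor of $n$ or of $n+1$, and we count these fixed points by a product (Proposition~\ref{Prop: orbits}).

Our evaluation lemma parallels an idea of Oh and Park \cite[Lemma 2.1]{OP20}. To evaluate Weyl's product for a $q$-dimension at $\zeta_d$, they separate the roots $\beta$ for which $d$ divides $(\beta,\rho)$. These roots contribute a ratio of integers, and all other factors cancel. From this they obtain a cyclic action with the prescribed fixed point numbers, but only abstractly. We give each step of their evaluation a geometric meaning (Lemma~\ref{Lem: key}):
\begin{itemize}
\item the selected roots index the coordinates on a fixed subspace;
\item the ratio is the degree of a finite map restricted to that subspace;
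\item the cancellation is forced by the Jacobian at a fixed point.
\end{itemize}
Degree arguments of this kind were used for the Lyashko--Looijenga map by Douvropoulos \cite{Dou18}; see also \cite{BRSW11}. We apply the lemma to two restrictions of the Wronski map. The varieties and their relation to tableaux are essentially due to Purbhoo, and we derive what we need about them from known theorems in type $A$. What is new is the passage from this geometry to the conjectured polynomials and to closed orbit formulas.

Hopkins also conjectured cyclic sieving for the shifted double staircases $\sigma_n+\sigma_k$. We settle $k=0$, and $k=n-1,n$ give trapezoids. The range $1\le k\le n-2$ is not treated here.

The paper is arranged as follows. Section~\ref{Sec: prelim} recalls promotion and relates the two polynomials to $q$-dimensions. Section~\ref{Sec: evaluation} contains the evaluation lemma, and Section~\ref{Sec: Wronski} collects the facts on Wronskians. The main theorem is proved in Section~\ref{Sec: CSP}. The last section gives the applications.

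\section{Staircase tableaux and $q$-dimensions}\label{Sec: prelim}

The case $n=1$ is trivial, so we assume $n\ge2$ throughout. We regard a standard tableau $T$ with $M$ cells, ordinary or shifted, as a chain of shapes $\emptyset=\la_0\subset\cdots\subset\la_M$. To form $\pr(T)$, delete the entry $1$, slide by jeu de taquin, lower all entries by one, and put $M$ in the vacated cell. Equivalently (see \cite{Sta09}), $\pr(T)$ is the chain $(\la'_j)$ with $\la'_0=\emptyset$ and $\la'_M=\la_M$ that obeys the \emph{local rule} for $1\le j<M$:
\begin{equation}\label{Eq: local}
\begin{gathered}
\la'_{j-1}\subsetneq\la'_j\subsetneq\la_{j+1},\text{ and $\la'_j\ne\la_j$ if and only if}\\
\text{the two cells of $\la_{j+1}/\la'_{j-1}$ are not adjacent.}
\end{gathered}
\end{equation}

We attach a root system $\Delta$ and a fundamental weight $\varpi$ to each of our shapes. Let the vectors $\epsilon_i$ be orthonormal, and choose positive roots so that $\rho=\sum_i i\epsilon_i$.
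\begin{itemize}
\item For $\delta_n$, take type $C_n$ and $\varpi=\epsilon_1+\cdots+\epsilon_n$. Put $\kappa=2$.
\item For $\sigma_n$, take type $D_{n+1}$ and $\varpi=\frac12(\epsilon_0+\cdots+\epsilon_n)$. Put $\kappa=1$.
\end{itemize}
Let $\Phi$ be the set of positive roots not orthogonal to $\varpi$. It consists of the $N$ roots $\epsilon_i+\epsilon_j$, with $1\le i\le j\le n$ in the first case and $0\le i<j\le n$ in the second. Each of them has $(\beta,\varpi)=\kappa$. The $q$-dimension of the crystal $B(m\varpi)$, normalized as in \cite{OP20}, is therefore
\[
\dim_qB(m\varpi)=\prod_{\beta\in\Phi}\frac{1-q^{\kappa m+(\beta,\rho)}}{1-q^{(\beta,\rho)}}.
\]
For $\la\in\{\delta_n,\sigma_n\}$ we thus have, as power series,
\begin{equation}\label{Eq: e}
e_\la(q)=\frac{\prod_{j=1}^N(1-q^{\kappa j})}{\prod_{\beta\in\Phi}(1-q^{(\beta,\rho)})}
=\prod_{j=1}^N(1-q^{\kappa j})\cdot\lim_{m\to\infty}\dim_qB(m\varpi).
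\end{equation}

\begin{lem}\label{Lem: count}
For $\la\in\{\delta_n,\sigma_n\}$, we have $e_\la(1)=\#\SYT(\la)$.
\end{lem}

\begin{proof}
For $\sigma_n$, the numbers $i+j$ with $0\le i<j\le n$ are the shifted hook lengths, so this is the shifted hook length formula. For $\delta_n$, note that
\[
\prod_{i=1}^j(i+j)=2^j\cdot1\cdot3\cdots(2j-1).
\]
The row of length $j$ in $\delta_n$ has hook lengths $1,3,\ldots,2j-1$. Hence $\prod_{\beta\in\Phi}(\beta,\rho)$ is $2^N$ times the product of all hook lengths, and the hook length formula applies.
\end{proof}

\section{Evaluations at roots of unity}\label{Sec: evaluation}

Let $y_1,\ldots,y_M$ be variables of positive degrees $v_1,\ldots,v_M$, and let $F_1,\ldots,F_M\in\C[y]$ be homogeneous of positive degrees $u_1,\ldots,u_M$. The map $F=(F_j):\C^M\to\C^M$ is $\C^\times$-equivariant, with weights $v_i$ on the source and $u_j$ on the target. We call $F$ a \emph{finite graded map} if $F^{-1}(0)=\{0\}$.

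In that case the $F_j$ form a regular sequence, and $\C[y]$ is a finite graded free module over $\C[F]$. This has three standard consequences:
\begin{itemize}
\item $F$ is proper, open and surjective.
\item The quotient $\C[y]/(F_1,\ldots,F_M)$ has Hilbert series
\[
f_F(q)=\frac{\prod_j(1-q^{u_j})}{\prod_i(1-q^{v_i})},
\]
so $f_F(q)\in\Z_{\ge0}[q]$.
\item Every scheme-theoretic fibre of $F$ has length $f_F(1)=\prod_ju_j/\prod_iv_i$.
\end{itemize}

\begin{lem}\label{Lem: key}
Let $F$ be a finite graded map and $\omega$ a primitive $d$th root of unity. Let $w$ be a point of the target that is fixed by $\omega$ and has reduced fibre. Put $I=\{i: d\mid v_i\}$ and $J=\{j:d\mid u_j\}$. Then
\[
\#\{y\in F^{-1}(w):\omega\cdot y=y\}=f_F(\omega)=
\begin{cases}
\prod_{j\in J}u_j\big/\prod_{i\in I}v_i&\text{if }\#I=\#J,\\
0&\text{otherwise.}
\end{cases}
\]
\end{lem}

\begin{proof}
The fixed subspaces of $\omega$ in the source and target are $\C^I$ and $\C^J$, and $F$ restricts to a map $F':\C^I\to\C^J$. Since $F'^{-1}(0)=\{0\}$, we have $\#I\le\#J$.

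Suppose that $y\in F^{-1}(w)$ is fixed by $\omega$. The fibre is reduced, so the Jacobian matrix of $F$ at $y$ is invertible. It intertwines $\mathrm{diag}(\omega^{v_i})$ and $\mathrm{diag}(\omega^{u_j})$. Therefore
\begin{equation}\label{Eq: residues}
\text{the multisets $\{v_i\}$ and $\{u_j\}$ agree modulo $d$.}
\end{equation}

If $\#I<\#J$, then \eqref{Eq: residues} fails, so there is no fixed point. In this case the numerator of $f_F$ vanishes at $\omega$ to higher order than the denominator, so $f_F(\omega)=0$.

If $\#I=\#J$, then $F'$ is a finite graded map. Its fibre over $w$ is a closed subscheme of $F^{-1}(w)$ and hence is reduced. So the number of fixed points is $\prod_Ju_j/\prod_Iv_i$. This number is positive, so \eqref{Eq: residues} holds. Consequently the factors of $f_F(q)$ with $j\notin J$ and $i\notin I$ cancel at $q=\omega$. The quotient of the remaining factors tends to $\prod_Ju_j/\prod_Iv_i$ as $q\to\omega$.
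\end{proof}

\section{Wronskians and promotion}\label{Sec: Wronski}

Let $V$ be the space of polynomials in $z$ of degree at most $2n$. Put $D=2N$, and let $R$ be the rectangle with $n$ rows and $n+1$ columns. For an $r$-dimensional subspace $x\subset V$, let $\Wr(x)$ be the Wronskian of a basis, scaled to be monic. The \emph{exponents} of $x$ at $a\in\C$ are the orders of vanishing $e_1>\cdots>e_r$ of its nonzero elements. They satisfy
\begin{equation}\label{Eq: order}
\mathrm{ord}_a\Wr(x)=e_1+\cdots+e_r-\tbinom r2.
\end{equation}
When $r=n$, the partition $(e_i-n+i)_{i}\subseteq R$ is the \emph{type} of $x$ at $a$, and its size is $\mathrm{ord}_a\Wr(x)$. The subspaces whose type at $a$ contains $\la$ form the Schubert variety $\Omega_\la(a)$.

Let $X$ be the set of $n$-dimensional subspaces with $\deg\Wr(x)=D$. Each $x\in X$ has a unique basis of the form
\begin{equation}\label{Eq: basis}
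f_i=z^{n+i}+\sum_{j=0}^ny_{ij}z^{n-j}\qquad(1\le i\le n),
\end{equation}
so $X\cong\C^D$. Let $c\in\C^\times$ act by $f(z)\mapsto f(z/c)$. Then $y_{ij}$ has degree $i+j$, and the coefficient of $z^{D-m}$ in $\Wr(x)$ is homogeneous of degree $m$. If $\Wr(x)=z^D$, then $x$ has type $R$ at $0$, so all $y_{ij}$ vanish. Thus $\Wr$ is a finite graded map from $X$ to the space of monic polynomials of degree $D$.

The following theorem is usually stated for points of the real line. A M\"obius transformation carries it to the unit circle.

\begin{thm}[Mukhin--Tarasov--Varchenko \cite{MTV09}]\label{Thm: MTV}
Let $a_1,\ldots,a_r$ be distinct points of the unit circle, and let $\sum_i|\la^{(i)}|=D$. Then the Schubert varieties $\Omega_{\la^{(i)}}(a_i)$ meet transversally in a reduced finite set. In particular, $\Wr^{-1}(h)$ is reduced if $h$ has $D$ distinct roots on the unit circle.
\end{thm}

For $M\ge1$, let $\cA_M$ be the convex set of real sequences $\theta=(\theta_i)_{i\in\Z}$ with $\theta_i<\theta_{i+1}$ and $\theta_{i+M}=\theta_i+2\pi$. Its closure $\overline\cA_M$ is defined by weak inequalities. Put
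\[
h_\theta=\prod_{i=1}^M\bigl(z-e^{\ii\,\theta_i}\bigr).
\]
The \emph{base point} $\theta^0$ is given by $\theta^0_i=2\pi i/M$, so that $h_{\theta^0}=z^M-1$.

A \emph{sheet} is a continuous map $s:\cA_D\to X$ with $\Wr(s(\theta))=h_\theta$. By Theorem~\ref{Thm: MTV}, every point over every $\theta\in\cA_D$ lies on exactly one sheet. Each sheet extends continuously to $\overline\cA_D$. Indeed, by properness and convexity its limit set at a boundary point is nonempty and connected, and this set lies in a finite fibre.

For $0<j-i<D$, choose $\theta\in\overline\cA_D$ with
\[
\theta_i<\theta_{i+1}=\cdots=\theta_j<\theta_{j+1},
\]
and let $\gamma_s(i,j)$ be the type of $s(\theta)$ at $e^{\ii\,\theta_j}$. This does not depend on $\theta$: such $\theta$ form a convex set, on which the type is semicontinuous and has constant size $j-i$. Put $\gamma_s(i,i)=\emptyset$ and $\gamma_s(i,i+D)=R$.

\begin{thm}[Purbhoo \cite{Pur10a,Pur13}, Speyer \cite{Spe14}]\label{Thm: PS}
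For every sheet $s$ and every $i\in\Z$, the chain
\[
T_i(s)=\bigl(\gamma_s(i,i),\gamma_s(i,i+1),\ldots,\gamma_s(i,i+D)\bigr)
\]
is a standard tableau of shape $R$, and $T_{i+1}(s)=\pr(T_i(s))$. The map $s\mapsto T_0(s)$ is a bijection from the set of sheets to $\SYT(R)$.
\end{thm}

In the language of \cite{Spe14}, the sheets are indexed by the cylindrical growth diagrams $\gamma_s$. For $x\in\Wr^{-1}(z^D-1)$, let $s_x$ be the sheet with $s_x(\theta^0)=x$, and write $\gamma_x$ for $\gamma_{s_x}$.

\begin{lem}\label{Lem: rotation}
We have $\gamma_{\zeta_D^{-1}\cdot x}(i,j)=\gamma_x(i+1,j+1)$.
\end{lem}

\begin{proof}
Put $\theta'_i=\theta_{i-1}+2\pi/D$. The map $\theta\mapsto\theta'$ fixes $\theta^0$, and $\theta\mapsto\zeta_D^{-1}\cdot s_x(\theta')$ is the sheet through $\zeta_D^{-1}\cdot x$. A collision of $\theta_{i+1},\ldots,\theta_j$ is a collision of $\theta'_{i+2},\ldots,\theta'_{j+1}$. Finally, the type of $c\cdot y$ at $ca$ equals the type of $y$ at $a$.
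\end{proof}

\begin{lem}\label{Lem: two points}
Suppose that $\Wr(x)=(z-a)^m(z-b)^{D-m}$ with $a\ne b$. Let $E$ be the set of exponents of $x$ at $a$. Then $x$ contains $(z-a)^e(z-b)^{2n-e}$ for every $e\in E$, and its exponents at $b$ are the numbers $2n-e$. In particular, $\gamma_s(j,i+D)$ determines $\gamma_s(i,j)$.
\end{lem}

\begin{proof}
Let $(e_i)$ and $(e_i')$ be the exponents at $a$ and $b$. Subspaces of $x$ of dimensions $i$ and $n+1-i$ meet nontrivially. So some nonzero element of $x$ vanishes to order at least $e_i$ at $a$ and at least $e'_{n+1-i}$ at $b$. Hence $e_i+e'_{n+1-i}\le2n$. By \eqref{Eq: order}, the left-hand sides add up to $D+n(n-1)=2n^2$, so equality holds for every $i$.

For the last claim, let $\theta_{i+1},\ldots,\theta_j$ collide at one point and $\theta_{j+1},\ldots,\theta_{i+D}$ at another.
\end{proof}

For $f,g\in V$, the polynomial
\[
\langle f,g\rangle=\sum_{e=0}^{2n}(-1)^ef^{(e)}g^{(2n-e)}
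\]
has zero derivative. It therefore defines a symmetric bilinear form on $V$. For every $a$, the value $\langle(z-a)^e,(z-a)^{e'}\rangle$ is nonzero exactly when $e+e'=2n$. We put $b_j=\langle z^{n+j},z^{n-j}\rangle$.

If $x\in X$ has exponent set $E$ at $a$, then the exponents of $x^\perp$ at $a$ are the numbers $2n-e$ with $e\in\{0,\ldots,2n\}\setminus E$. By \eqref{Eq: order}, the two Wronskians vanish to the same order at every $a$. Thus
\begin{equation}\label{Eq: perp}
\Wr(x^\perp)=\Wr(x).
\end{equation}

\section{Cyclic sieving phenomena for staircase tableaux}\label{Sec: CSP}

We now construct, for each of the two shapes, a finite graded map with a fibre that models promotion. We begin with $\delta_n$, using the embedding of \cite{Pur18}.

Let $V'\subset V$ be spanned by the $z^{n+j}$ with $j\ne0$. Define an operator $K$ on $V'$ by $Kz^{n+j}=(-1)^jj^{-1}z^{n+j}$. Then $(f,g)\mapsto\langle f,Kg\rangle$ is a symplectic form on $V'$. Let $Y$ be the set of $x\in X$ that are Lagrangian subspaces of $V'$.

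In the coordinates \eqref{Eq: basis}, $Y$ is cut out by the linear equations
\[
y_{i0}=0,\qquad c_iy_{ji}=c_jy_{ij}\qquad(1\le i,j\le n),
\]
where $c_j=\langle z^{n+j},Kz^{n-j}\rangle\neq0$. So $Y\cong\C^N$ is closed and $\C^\times$-stable. Its coordinates $y_{ij}$, for $1\le i\le j\le n$, have degrees $i+j$.

\begin{lem}\label{Lem: LG}
Let $x\in Y$.
\begin{enumerate}
\item $\Wr(x)$ is an even polynomial.
\item If $\Wr(x)=(z^2-1)^N$, then $x$ has type $\delta_n$ at $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $x^\perp=\C z^n\oplus Kx$. Put $H=z\frac{d}{dz}-n$. For any $g_1,\ldots,g_n$, the Wronskian determinants satisfy
\[
\Wr(z^n,g_1,\ldots,g_n)=z^{n(n+1)}\Wr\bigl((z^{-n}g_1)',\ldots,(z^{-n}g_n)'\bigr)=\Wr(Hg_1,\ldots,Hg_n),
\]
because $(z^{-n}g)'=z^{-n-1}Hg$. Hence \eqref{Eq: perp} gives $\Wr(x)=\Wr(HKx)$. Now $HKf(z)=(-1)^nf(-z)$ for $f\in V'$. Since $\Wr(x)$ is monic of even degree, it follows that $\Wr(x)(z)=\Wr(x)(-z)$.

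(2) Let $e$ be an exponent of $x$ at $1$. By Lemma~\ref{Lem: two points}, $(z-1)^e(z+1)^{2n-e}$ lies in $V'$, so its coefficient of $z^n$ is zero. Substituting $z=e^{2\ii\,t}$ shows that this coefficient is a nonzero multiple of
\[
\int_0^\pi\sin^et\,\cos^{2n-e}t\,dt.
\]
The integral is positive when $e$ is even. So all $n$ exponents are odd, and they must be $1,3,\ldots,2n-1$. The corresponding type is $\delta_n$.
\end{proof}

By Lemma~\ref{Lem: LG}(1), the Wronskian restricts to a finite graded map
\[
F:Y\longrightarrow\{\text{even monic polynomials of degree }D\}\cong\C^N.
\]
Its components have degrees $2,4,\ldots,2N$, so $f_F(q)=e_{\delta_n}(q)$.

\begin{prop}\label{Prop: LG}
The fibre $F^{-1}(z^D-1)$ is reduced. There is a bijection $S:F^{-1}(z^D-1)\to\SYT(\delta_n)$ such that $S(\zeta_D^{-1}\cdot x)=\pr(S(x))$.
\end{prop}

\begin{proof}
Let $\cA'\subset\cA_D$ be the convex subset on which $\theta_{i+N}=\theta_i+\pi$ for all $i$. It contains $\theta^0$. For $\theta\in\cA'$, the polynomial $h_\theta$ is even. The fibre $F^{-1}(h_\theta)$ is a closed subscheme of $\Wr^{-1}(h_\theta)$, so it is reduced by Theorem~\ref{Thm: MTV}. These fibres therefore form a covering space of $\cA'$.

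Let $x\in F^{-1}(z^D-1)$. By uniqueness of lifts, $s_x$ maps $\cA'$ into $Y$. Since $Y$ is closed, $s_x$ also maps the closure of $\cA'$ into $Y$. For any $i$, this closure contains the point with $\theta_{i+1}=\cdots=\theta_{i+N}=0$, at which $h_\theta=(z^2-1)^N$. Lemma~\ref{Lem: LG}(2) now gives
\[
\gamma_x(i,i+N)=\delta_n\qquad\text{for all }i\in\Z.
\]

Thus $S_i(x)=(\gamma_x(i,i),\ldots,\gamma_x(i,i+N))$ is a standard tableau of shape $\delta_n$. By Theorem~\ref{Thm: PS}, the chains $S_i(x)$ and $S_{i+1}(x)$ obey \eqref{Eq: local}. They end in the same shape, so $S_{i+1}(x)=\pr(S_i(x))$. By Lemma~\ref{Lem: rotation}, the map $S=S_0$ is equivariant.

The tableau $S(x)$ determines every $S_i(x)$, and hence every $\gamma_x(i,j)$ with $j-i\le N$. By Lemma~\ref{Lem: two points}, it determines all of $\gamma_x$. So $S$ is injective by Theorem~\ref{Thm: PS}. The fibre has $e_{\delta_n}(1)$ points, so $S$ is bijective by Lemma~\ref{Lem: count}.
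\end{proof}

\begin{Ex}
Let $n=2$. The points of $Y$ are spanned by $z^3+az+b$ and $z^4+2bz+c$, where $a,b,c$ have degrees $2,3,4$. Their Wronskian is
\[
z^6+3az^4-3cz^2+(2b^2-ac).
\]
The fibre over $z^6-1$ is given by $a=c=0$ and $2b^2=-1$. Its two points are exchanged by $\zeta_6$, just as promotion exchanges the two tableaux of shape $(2,1)$. Here $e_{\delta_2}(q)=1+q^3$.
\end{Ex}

We turn to $\sigma_n$, using the orthogonal Grassmannian as in \cite{Pur10b,Pur11}. Let $Z$ be the set of $x\in X$ that are isotropic for $\langle\ ,\ \rangle$. It is defined by the equations
\[
b_iy_{ji}+b_jy_{ij}+b_0y_{i0}y_{j0}=0\qquad(1\le i\le j\le n).
\]
So $Z\cong\C^N$ is closed and $\C^\times$-stable. Its coordinates $y_{ij}$, for $0\le j<i\le n$, have degrees $i+j$.

For a shifted shape $\mu\subseteq\sigma_n$, let $\widetilde\mu\subseteq R$ be the shape obtained by replacing each cell $(r,c)$, $r\le c$, by the two cells $(r,c+1)$ and $(c,r)$. Its Frobenius notation is $(\mu_1,\mu_2,\ldots\mid\mu_1-1,\mu_2-1,\ldots)$. In particular $\widetilde{(1)}=(2)$ and $\widetilde{\sigma_n}=R$.

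\begin{lem}\label{Lem: OG}
\begin{enumerate}
\item The type of $x\in Z$ at any point has the form $\widetilde\mu$.
\item There is a finite graded map $P$ from $Z$ to the monic polynomials of degree $N$ such that $\Wr(x)=P(x)^2$. It satisfies $f_P(q)=e_{\sigma_n}(q)$.
\item For $\theta\in\cA_N$, the fibre $P^{-1}(h_\theta)$ is reduced.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Two polynomials that vanish at $a$ to orders exactly $e$ and $2n-e$ are not orthogonal. So the exponents of $x$ omit $n$ and include exactly one number from each pair $\{n+j,n-j\}$. The type is then $\widetilde\mu$, where the parts of $\mu$ are those $j$ for which $n+j$ is an exponent.

(2) By (1), every root of $\Wr(x)$ has even multiplicity. The coefficients of the monic square root are homogeneous polynomials in those of $\Wr(x)$, of degrees $1,\ldots,N$. Moreover, $P(x)=z^N$ forces $\Wr(x)=z^D$, and so $x$ is the origin.

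(3) This argument is from \cite{Pur10b}. The variety $Z$ is open in the orthogonal Grassmannian $OG(n,V)$. The Picard group of $OG(n,V)$ is $\Z$, and the Pl\"ucker class is twice its positive generator. For fixed $a$, the condition $\Wr(x)(a)=0$ is a Pl\"ucker hyperplane section, and on $Z$ it is twice the divisor $P(x)(a)=0$. The latter divisor is therefore reduced. By (1), it lies in $\Omega_{(2)}(a)$. Hence $P^{-1}(h_\theta)$ is a closed subscheme of
\begin{equation}\label{Eq: intersection}
\bigcap_{i=1}^N\Omega_{(2)}\bigl(e^{\ii\,\theta_i}\bigr),
\end{equation}
which is reduced and finite by Theorem~\ref{Thm: MTV}.
\end{proof}

\begin{prop}\label{Prop: OG}
There is a bijection $S:P^{-1}(z^N-1)\to\SYT(\sigma_n)$ such that $S(\zeta_N^{-1}\cdot x)=\pr(S(x))$.
\end{prop}

\begin{proof}
Let $x\in P^{-1}(z^N-1)$. By Lemma~\ref{Lem: OG}(3), there is a unique continuous map $t_x:\cA_N\to Z$ with $P(t_x(\theta))=h_\theta$ and $t_x(\theta^0)=x$. As in Section~\ref{Sec: Wronski}, it extends to $\overline\cA_N$. For $0<j-i<N$, a collision of exactly $\theta_{i+1},\ldots,\theta_j$ produces a well-defined type, which we write as $\widetilde{\mu_x(i,j)}$. Put $\mu_x(i,i)=\emptyset$ and $\mu_x(i,i+N)=\sigma_n$. The proof of Lemma~\ref{Lem: rotation} gives
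\begin{equation}\label{Eq: shift}
\mu_{\zeta_N^{-1}\cdot x}(i,j)=\mu_x(i+1,j+1).
\end{equation}

\emph{Step 1: comparison with a sheet.} For $\theta\in\overline\cA_N$, define $\widehat\theta\in\overline\cA_D$ by $\widehat\theta_{2i-1}=\widehat\theta_{2i}=\theta_i$. Since $\Wr$ is open and there are finitely many sheets, some sheet $s$ satisfies $s(\widehat{\theta^0})=x$. Then $\gamma_s(2i,2i+2)=(2)$ for all $i$.

For $\theta\in\cA_N$, both $s(\widehat\theta)$ and $t_x(\theta)$ therefore lie in \eqref{Eq: intersection}. By transversality, the points of \eqref{Eq: intersection} have unique local continuations in $\theta$. The two maps agree at $\theta^0$, so they agree on $\cA_N$ and on its closure. Hence
\begin{equation}\label{Eq: double}
\gamma_s(2i,2j)=\widetilde{\mu_x(i,j)}.
\end{equation}
In particular, $S_i(x)=(\mu_x(i,i),\ldots,\mu_x(i,i+N))$ is a standard tableau of shape $\sigma_n$.

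\emph{Step 2: the local rule.} For $0<j-i<N$, consider the two-cell skew shape $\mu_x(i,j+1)/\mu_x(i+1,j)$. By \eqref{Eq: double} and Theorem~\ref{Thm: PS}, both $\mu_x(i,j)$ and $\mu_x(i+1,j+1)$ are intermediate shapes. If the two cells are adjacent, there is only one intermediate shape, so these two shapes coincide.

Suppose that the two cells are not adjacent. They are not both diagonal cells, since a skew shape containing two diagonal cells has at least three cells. It follows that neither cell in the double of the first is adjacent to a cell in the double of the second. Apply \eqref{Eq: local} to the four unit squares of $\gamma_s$ with first index in $[2i,2i+2]$ and second index in $[2j,2j+2]$. Each application exchanges two nonadjacent cells. So the two doubles are exchanged, and $\mu_x(i+1,j+1)\ne\mu_x(i,j)$.

This proves that $S_{i+1}(x)=\pr(S_i(x))$. By \eqref{Eq: shift}, the map $S=S_0$ is equivariant.

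\emph{Step 3: bijectivity.} By \eqref{Eq: double}, the tableau $S(x)$ determines the pair of cells of $T_0(s)$ that contain $2i+1$ and $2i+2$, for each $i$. Jeu de taquin preserves descents, and $\gamma_s(2i,2i+2)=(2)$. So $2i+2$ is not in a lower row than $2i+1$, and this fixes the positions of both entries. Thus $S(x)$ determines $T_0(s)$, hence $s$, and hence $x$. The fibre has $e_{\sigma_n}(1)$ points, so $S$ is bijective by Lemma~\ref{Lem: count}.
\end{proof}

We can now prove the main result.

\begin{thm}\label{Thm: main}
Let $\la=\delta_n$ and $\kappa=2$, or let $\la=\sigma_n$ and $\kappa=1$. Then $e_\la(q)\in\Z_{\ge0}[q]$, and promotion generates an action on $\SYT(\la)$ of the cyclic group $C$ of order $\kappa N$. The triple
\[
\bigl(\SYT(\la),\,C,\,e_\la(q)\bigr)
\]
exhibits the cyclic sieving phenomenon.
\end{thm}

\begin{proof}
The polynomial $e_\la(q)$ equals $f_F(q)$ or $f_P(q)$, so its coefficients are nonnegative integers. The point $z^{\kappa N}-1$ of the target is fixed by all $\kappa N$th roots of unity, and its fibre is reduced. Propositions~\ref{Prop: LG} and~\ref{Prop: OG} identify this fibre with $\SYT(\la)$, in such a way that $\zeta_{\kappa N}^{-1}$ acts as promotion.

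An element of $C$ of order $d$ generates the same subgroup as $\zeta_d$, so it has the same fixed points. By Lemma~\ref{Lem: key}, there are $e_\la(\zeta_d)$ of them.
\end{proof}

\section{Application to orbits and reduced words}\label{Sec: application}

Keep the notation of Theorem~\ref{Thm: main}. For $d\mid\kappa N$, let $\mathsf b_d$ be the number of tableaux fixed by an element of $C$ of order $d$. Following \cite{OP20}, put
\[
\Phi_d=\{\beta\in\Phi:\ d\text{ divides }(\beta,\rho)\}.
\]

\begin{prop}\label{Prop: orbits}
If $d$ is odd and divides $n$ or $n+1$, then
\[
\mathsf b_d=\kappa^{N/d}\,(N/d)!\prod_{\beta\in\Phi_d}\frac{d}{(\beta,\rho)}.
\]
For every other divisor $d$ of $\kappa N$, we have $\mathsf b_d=0$. The number of orbits of size $\kappa N/d$ is
\[
\frac{d}{\kappa N}\sum_{k\mid(\kappa N/d)}\mu(k)\,\mathsf b_{dk},
\]
where $\mu$ is the M\"obius function.
\end{prop}

\begin{proof}
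By Lemma~\ref{Lem: key} and \eqref{Eq: e}, we must compare $\#\Phi_d$ with the number of $j\in\{1,\ldots,N\}$ for which $d\mid\kappa j$.

First let $d=2$. For $\delta_n$, all $N$ values of $j$ count, whereas $\epsilon_1+\epsilon_2\notin\Phi_2$. For $\sigma_n$, we have
\[
\#\Phi_2=N-\lfloor(n+1)^2/4\rfloor<N/2.
\]
So $\mathsf b_2=0$ in both cases. A cyclic group of even order contains an element of order two, so $\mathsf b_d=0$ for all even $d$.

Now let $d$ be odd, so that $d\mid N$ and there are $N/d$ values of $j$. Write $n=ad+r$ with $0\le r<d$. The number of ordered pairs $(i,j)\in\{1,\ldots,n\}^2$ with $d\mid i+j$ is
\[
a^2d+2ar+\max(0,2r+1-d).
\]
There are $a$ such pairs with $i=j$. There are also $a$ pairs $(0,j)$ with $1\le j\le n$ and $d\mid j$. For both shapes it follows that
\[
2(N/d-\#\Phi_d)=\frac{r(r+1)}d-\max(0,2r+1-d).
\]
The right-hand side equals $r(r+1)/d$ if $2r+1\le d$, and $(d-r)(d-r-1)/d$ otherwise. So it vanishes exactly when $r=0$ or $r=d-1$. In those cases Lemma~\ref{Lem: key} gives
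\[
\mathsf b_d=\frac{(\kappa d)^{N/d}(N/d)!}{\prod_{\beta\in\Phi_d}(\beta,\rho)},
\]
which is the stated product. The last formula follows by M\"obius inversion over the stabilizers.
\end{proof}

\begin{Ex}
Let $n=5$, so that $N=15$.
\begin{enumerate}
\item For $\delta_5$, the values $(\beta,\rho)$ are $3,6,6,6,9$ on $\Phi_3$ and $5,5,10$ on $\Phi_5$. Hence $\mathsf b_1=292864$, $\mathsf b_3=160$ and $\mathsf b_5=24$. There are $9756$ orbits of size $30$, sixteen of size $10$ and four of size $6$.
\item For $\sigma_5$, we get $\mathsf b_1=286$, $\mathsf b_3=10$ and $\mathsf b_5=6$. There are eighteen orbits of size $15$, two of size $5$ and two of size $3$.
\end{enumerate}
\end{Ex}

Finally, let $\mathrm{Red}(w_0)$ be the set of reduced words of the longest element of the symmetric group $\mathfrak S_{n+1}$. Put $\bar a=n+1-a$. The \emph{rotation}
\[
(a_1,\ldots,a_N)\longmapsto(a_2,\ldots,a_N,\bar a_1)
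\]
generates an action of $\Z/2N\Z$ on $\mathrm{Red}(w_0)$.

\begin{cor}
The triple $(\mathrm{Red}(w_0),\Z/2N\Z,e_{\delta_n}(q))$ exhibits the cyclic sieving phenomenon. For an odd divisor $d$ of $N$, the number of reduced words of $w_0$ of the form $u\bar uu\cdots\bar uu$, with $d$ factors, is the number $\mathsf b_d$ for $\delta_n$ in Proposition~\ref{Prop: orbits}.
\end{cor}

\begin{proof}
The Edelman--Greene bijection $\SYT(\delta_n)\to\mathrm{Red}(w_0)$ carries promotion to rotation or its inverse, depending on conventions \cite{EG87,Hai92}. So the first claim follows from Theorem~\ref{Thm: main}.

Extend a word to a sequence indexed by $\Z$ by the rule $a_{i+N}=\bar a_i$. Since $d$ is odd, this sequence has period $2N/d$ if and only if $a_{i+N/d}=\bar a_i$ for all $i$. So the words in the second claim are exactly the fixed points of an element of order $d$.
\end{proof}

\end{document}
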